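\documentclass[reqno]{amsart}
\usepackage{lmodern,amssymb,mathtools}
\usepackage{cite,hyperref,cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cro}{cr}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Wick renormalisation in non-commutative probability]{Wick renormalisation in non-commutative probability.\\ Global solutions of the $\Phi^4_3$ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Wick polynomials, free probability, $q$-Gaussian variables, stochastic quantisation, singular stochastic PDEs, Feynman diagrams}
\subjclass[2020]{46L53, 46L54, 60H17, 81T18}

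\begin{abstract}
We prove that the dynamical $\Phi^4_3$ model driven by $q$-Gaussian white noise, $-1<q<1$, is globally well posed on the torus and on $\R^3$, for every mass and coupling constant. The case $q=0$ is that of free probability. Solutions come down from infinity in operator norm, uniformly in space and at a deterministic rate. For a steep single well there is a unique stationary solution, and it attracts all others. For a deep double well there are at least two stable stationary solutions, even on the torus.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Wick polynomials give a meaning to powers of random fields that are too rough to be multiplied. The standard test of this procedure is the stochastic quantisation equation
\begin{equation}\label{eq:formal}
 (\partial_t-\Delta)u=-u^3+au+\sqrt2\,\sigma\,\xi,
\end{equation}
where $\xi$ is space-time white noise. In two space dimensions it suffices to replace the cube by its Wick polynomial \cite{DPD03}. In three dimensions \eqref{eq:formal} is the dynamical $\Phi^4_3$ model, and a second counterterm is needed. Local solutions were constructed by Hairer \cite{Hai14} and by Catellier and Chouk \cite{CC18}. Mourrat and Weber \cite{MW17} proved that solutions on the torus are global and obey bounds independent of the initial condition. The whole space was treated in \cite{GH19,MoW20}. Such global bounds are what allows one to build a field theory from the equation.

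One can also drive \eqref{eq:formal} by an operator-valued noise. The basic examples are the $q$-Gaussian noises of Bo\.zejko and Speicher \cite{BS91}, which include the free noise at $q=0$. In the free case, equations of this kind were proposed as a description of the master field of a large matrix model, see \cite{Dou95}. When there is no space variable, their long-time behaviour has been studied in \cite{BiS01,GS09,WY26}.

The algebraic side of Wick ordering is well understood in this setting. Effros and Popa \cite{EP03} described the $q$-Wick products and Anshelevich \cite{Ans04} the free Appell polynomials. Ebrahimi-Fard, Patras, Tapia and Zambotti \cite{EPTZ20} obtained the free Wick polynomials from the action of a group of characters, extending their treatment \cite{EPTZ18} of the classical case. Their work is our starting point. We ask whether non-commutative Wick ordering leads, as the classical one does, to interacting fields defined for all times.

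The closest earlier result is due to Chandra, Hairer and Peev \cite{CHP25}. They develop a non-commutative theory of regularity structures and show that \eqref{eq:formal} with $q$-Gaussian noise has \emph{local in time} solutions on the three-dimensional torus. A central difficulty is the product $ZxZ$, in which an unknown operator $x$ sits between two singular fields. They control it by replacing the operator norm with a stronger Banach algebra norm. That algebra is not a $C^*$-algebra, whereas the damping effect of $-u^3$ is a matter of positivity. We know of no global result in three dimensions for any $q\in(-1,1)$.

In this article we prove global well-posedness for all $q\in(-1,1)$, $a\in\R$ and $\sigma>0$, on the torus and on $\R^3$ (\Cref{thm:global}). The initial condition is an arbitrary self-adjoint distribution of regularity $-\alpha$, $\frac12<\alpha<\frac23$, with values in the von Neumann algebra of the past. If $Z$ is a fixed linear functional of the noise, defined below, then the solution started at time $0$ satisfies
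\[
 \sup_x\|u(t,x)-Z(t,x)\|\le C\,(1+t^{-1/2})
\]
in operator norm, with $C$ independent of the initial condition and of the volume. We also exhibit a phase transition (\Cref{thm:stationary}).

The proof uses no norm stronger than the operator norm. On a short time interval we apply the Wick rule only to the new noise, and treat everything that came before as an operator coefficient. The resulting tree expansion converges, with a radius that depends only on the operator norms of these coefficients. It shows that a large solution stays close to a solution of the deterministic equation, which obeys a maximum principle. The argument can then be restarted.

Several ingredients have predecessors. The convergence of planar expansions goes back to 't~Hooft \cite{tH82}, and exponential bounds on convergent Feynman graphs can be found in \cite{FMRS85}. Our induction on diagrams is modelled on Polchinski's flow equation \cite{Pol84}. In the commutative theory, scaling has been used to turn a large field into a small noise in \cite{MoW20,CG25}.

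The sections are arranged as follows. \Cref{sect:wick} establishes a Wick rule with operator coefficients and computes the two counterterms. \Cref{sect:equation} defines the renormalised equation and states the theorems. \Cref{sect:diagrams} contains a bound on Feynman diagrams, which is applied to the tree expansion in \Cref{sect:trees}. Global solutions are constructed in \Cref{sect:global} and stationary solutions in \Cref{sect:stationary}.

Throughout, $q\in(-1,1)$ and $\alpha\in(\frac12,\frac23)$ are fixed, and $0^0=1$. The letters $C$ and $K$ denote constants that may change from line to line. In Sections \ref{sect:diagrams} and \ref{sect:trees} they depend only on $q$ and $\alpha$, unless stated otherwise.

\section{Wick contractions of $q$-Gaussian variables}
\label{sect:wick}

We first recall some facts from \cite{BS91,BKS97}. Let $H$ be a real Hilbert space. The von Neumann algebra $\Gamma_q(H)$ is generated by self-adjoint operators $\xi(f)$, linear in $f\in H$. It carries a faithful normal tracial state $\varphi$ such that
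\begin{equation}\label{eq:wickrule}
 \varphi\big(\xi(f_1)\cdots\xi(f_n)\big)=\sum_{\pi\in\Pi_2(n)}q^{\cro(\pi)}\prod_{\{i,j\}\in\pi}\langle f_i,f_j\rangle .
\end{equation}
Here $\Pi_2(n)$ is the set of pairings of $\{1,\dots,n\}$ and $\cro(\pi)$ is the number of crossings. One has $\|\xi(f)\|\le2(1-|q|)^{-1/2}\|f\|$. Using this with $|q|$ in place of $q$ gives
\begin{equation}\label{eq:sumpairings}
 \sum_{\pi\in\Pi_2(n)}|q|^{\cro(\pi)}\le 2^n(1-|q|)^{-n/2}.
\end{equation}
For complex $f$ we extend $\xi$ linearly and $\langle\cdot,\cdot\rangle$ bilinearly.

A contraction $T\colon H\to H'$ induces a normal, unital, completely positive and trace-preserving map $\Gamma_q(T)$, which acts as $T^{\otimes n}$ on the $n$-th chaos. If $T$ is an isometry, this is the embedding that sends $\xi(f)$ to $\xi(Tf)$. If $T$ is an orthogonal projection, it is a conditional expectation. We write
\[
 \Gamma\coloneqq\Gamma_q(q\,\id).
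\]
For $q=0$ this is the map $x\mapsto\varphi(x)1$.

The next lemma is the reason why the operator norm suffices. Related formulas appear in \cite{DM03,CHP25}.

\begin{lemma}\label{lem:coefficients}
Let $H_0\subset H$ be a closed subspace. There are multilinear forms $\varphi_\pi$ on $\Gamma_q(H_0)$, $\pi\in\Pi_2(n)$, with $|\varphi_\pi(x_0,\dots,x_n)|\le\prod_i\|x_i\|$, such that for all $f_1,\dots,f_n\perp H_0$
\[
 \varphi\big(x_0\xi(f_1)x_1\cdots\xi(f_n)x_n\big)=\sum_{\pi\in\Pi_2(n)}q^{\cro(\pi)}\varphi_\pi(x_0,\dots,x_n)\prod_{\{i,j\}\in\pi}\langle f_i,f_j\rangle .
\]
\end{lemma}

\begin{proof}
Fix $\pi$. A pair $\{j<k\}\in\pi$ \emph{encloses} $x_i$ if $j\le i<k$. Let $B_i\subset\pi$ be the set of these pairs. Take unit vectors $e^0,e^1\in\R^2$ with inner product $q$, and for $B\subset\pi$ put $e_B\coloneqq\bigotimes_{b\in\pi}e^{\mathbf 1_B(b)}$. Then $\langle e_B,e_{B'}\rangle=q^{|B\triangle B'|}$. Let $\iota_B$ be the embedding induced by the isometry $f\mapsto f\otimes e_B$ of $H_0$, and define
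\[
 \varphi_\pi(x_0,\dots,x_n)\coloneqq\varphi\big(\iota_{B_0}(x_0)\cdots\iota_{B_n}(x_n)\big).
\]
The bound is clear. Suppose that the $x_i$ are monomials in $\xi(H_0)$. A pair that links a letter of $x_i$ to a letter of $x_j$ crosses exactly the pairs in $B_i\triangle B_j$, so the identity follows from \eqref{eq:wickrule}. Both sides are separately normal in the $x_i$, which gives the general case.
\end{proof}

An \emph{auxiliary letter} is a variable $\zeta_i=\xi(e_i)$, where the $e_i$ are orthonormal and orthogonal to $H_0$. Such vectors exist after enlarging $H$.

\begin{lemma}\label{lem:contraction}
Let $W$ be a word in which $x\in\Gamma_q(H_0)$ occurs once and all other letters are auxiliary, each occurring twice. Suppose that these pairs have $k$ crossings and that $m$ of them enclose $x$. Then the conditional expectation of $W$ onto $\Gamma_q(H_0)$ is $q^k\Gamma^mx$.
\end{lemma}

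\begin{proof}
Let $y\in\Gamma_q(H_0)$. Only one pairing contributes to $\varphi(yW)$. Hence, for a set $B$ with $m$ elements,
$\varphi(yW)=q^k\varphi(\iota_\emptyset(y)\iota_B(x))=q^k\varphi(y\,\Gamma^mx)$.
\end{proof}

We call $q^k\Gamma^mx$ the \emph{contraction} of $W$. The contractions of $\zeta_1\zeta_1x$, $\zeta_1x\zeta_1$ and $x\zeta_1\zeta_1$ add up to $D_1x$, where
\begin{equation}\label{eq:D1}
 D_1\coloneqq2+\Gamma .
\end{equation}
Next consider a product of three factors, one of which is itself a product of three factors. Put $\zeta_1,\zeta_2$, in this order, in the two outer positions. Put $x$ in one inner position, and $\zeta_1,\zeta_2$ in either order in the other two. This gives $18$ words, for example $\zeta_1(\zeta_2x\zeta_1)\zeta_2$, whose contraction is $q\Gamma^2x$. The six words with the bracket on the left contribute $(1+q)(1+\Gamma+\Gamma^2)x$, as do those with the bracket on the right. The remaining six contribute $(1+2(1+q)\Gamma+q\Gamma^2)x$. The total is $D_2x$, where
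\begin{equation}\label{eq:D2}
 D_2\coloneqq(3+2q)+4(1+q)\Gamma+(2+3q)\Gamma^2 .
\end{equation}

\begin{remark}
If $x=\xi(f)$ and $c=\|f\|^2$, then $x^3-cD_1x=x^3-(2+q)cx$ is the third Wick power of $x$. For $q=0$ it is the evaluation of the free Wick polynomial $\mathrm W(xxx)$ of \cite{EPTZ20}. Setting $q=1$ and $\Gamma=\id$ in \eqref{eq:D1} and \eqref{eq:D2} gives the classical coefficients $3$ and $18$.
\end{remark}

\section{The renormalised equation}
\label{sect:equation}

Let $\X=\R^3/L\mathbb Z^3$ with $1\le L\le\infty$, where $L=\infty$ stands for $\R^3$. Put
\[
 A\coloneqq\Gamma_q\big(L^2(\R\times\X)\big),\qquad A_s\coloneqq\Gamma_q\big(L^2((-\infty,s]\times\X)\big).
\]
The map $\xi$ is then a $q$-Gaussian white noise, and $\Gamma$ preserves each $A_s$. For an $A$-valued function, $\|\cdot\|_\infty$ is the supremum of the operator norm. We write $P_t$ for the heat kernel on $\X$ and for convolution with it. Uniformly in $L$, for $0<t\le4$ and $1\le p\le\infty$,
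\begin{equation}\label{eq:heat}
 \|P_t\|_{L^p}+t^{1/2}\|\nabla P_t\|_{L^p}+t\|\partial_tP_t\|_{L^p}\le Ct^{-\frac32(1-\frac1p)} .
\end{equation}
Let $\mathcal C_s$ be the Besov space of $A_s$-valued tempered distributions $w$ on $\X$ with
\[
 \|w\|_{-\alpha}\coloneqq\sup_{0<t\le1}t^{\alpha/2}\|P_tw\|_\infty<\infty .
\]
Note that $\|P_1w\|_\infty\le\|w\|_{-\alpha}\le\|w\|_\infty$.

A \emph{smoothing kernel} is an even complex function $\rho\in C_c^\infty(\R^3)$, periodised if $L<\infty$. For smoothing kernels $\rho,\rho'$ we set
\begin{align*}
 Z^s_\rho(t,x)&\coloneqq\sqrt2\int_{(s,t)\times\X}(\rho*P_{t-t'})(x-y)\,\xi(dt',dy),\\
 Q_{\rho,\rho'}(t,x)&\coloneqq\int_{|t|}^2(\rho*\rho'*P_{t'})(x)\,dt'\qquad(|t|\le1),\\
 c_1(\rho)&\coloneqq Q_{\rho,\rho}(0,0),\qquad c_2(\rho)\coloneqq\int_0^1\!\!\int_\X P_t(x)\,Q_{\rho,\rho}(t,x)^2\,dx\,dt .
\end{align*}
Let $M=m_0+m_1\Gamma+m_2\Gamma^2$. We identify $M$ with its complex coefficients and put $|M|\coloneqq\sum_j|m_j|$. The regularised equation is
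\begin{equation}\label{eq:reg}
 (\partial_t-\Delta)u=-u^3+\big(c_1(\rho)D_1-c_2(\rho)D_2+M\big)u+\sqrt2\,\rho*\xi .
\end{equation}

\begin{definition}
A solution of \eqref{eq:reg} on $(s,T]$ with initial condition $w\in\mathcal C_s$ is a norm-continuous map $u\colon(s,T]\times\X\to A$ such that $(t-s)^{\alpha/2}\|u(t)\|_\infty$ is bounded and
\[
 u(t)=P_{t-s}w+Z^s_\rho(t)+\int_s^tP_{t-t'}\big[-u^3+(c_1D_1-c_2D_2+M)u\big](t')\,dt' .
\]
\end{definition}

The integral converges because $3\alpha<2$. Solutions are unique by Gronwall's lemma, and solutions on consecutive intervals can be concatenated. By uniqueness, $u$ is self-adjoint if $w$ is self-adjoint and $\rho,M$ are real.

Fix $\sigma>0$, $a\in\R$ and an even function $\varrho\ge0$ in $C^\infty_c(\R^3)$ with integral one. Put $\varrho_\eps\coloneqq\eps^{-3}\varrho(\cdot/\eps)$. Let $u_\eps$ be the solution of \eqref{eq:reg} with
\[
 \rho=\sigma\varrho_\eps,\qquad M=a,
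\]
and let $Z_\eps(t)\coloneqq Z^{t-1}_\rho(t)$. As $\eps\to0$, the constants $c_1$ and $c_2$ diverge like $\eps^{-1}$ and $|\log\eps|$. The counterterms thus have the form found in \cite{CHP25}. The field $u_\eps/\sigma$ is driven by a noise of unit strength and has coupling constant $\sigma^2$, so all positive couplings are covered.

\begin{theorem}\label{thm:global}
Let $s\in\R$ and let $w\in\mathcal C_s$ be self-adjoint.
\begin{enumerate}
\item The solution $u_\eps$ with initial condition $w$ exists for all $t>s$, and
\begin{equation}\label{eq:comingdown}
 \|u_\eps(t)-Z_\eps(t)\|_\infty\le C\big(1+(t-s)^{-1/2}\big).
\end{equation}
The constant depends only on $q,\alpha,\sigma,a$. In particular it is independent of $w$, $\eps$ and $L$.
\item As $\eps\to0$, $u_\eps(t)$ converges in $\|\cdot\|_{-\alpha}$, uniformly on bounded time intervals, to a self-adjoint element $U(t,s)w\in\mathcal C_t$. The limit does not depend on $\varrho$ and satisfies \eqref{eq:comingdown} with $Z=\lim Z_\eps$.
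\item The maps $U(t,s)$ are Lipschitz on bounded sets, and $U(t,t')U(t',s)=U(t,s)$ for $s<t'<t$.
\end{enumerate}
\end{theorem}

A translation of $\R\times\X$ by $(t',x')$ induces an automorphism $\Theta_{t',x'}$ of $A$. It commutes with $\Gamma$, so the equation is covariant under translations.

\begin{definition}
An \emph{entire solution} is a family of self-adjoint $u(t)\in\mathcal C_t$, $t\in\R$, with $u(t)=U(t,s)u(s)$ for all $s<t$. It is \emph{stationary} if $u(t+t',\cdot+x')=\Theta_{t',x'}u(t,\cdot)$ for all $t,t',x'$.
\end{definition}

For a stationary solution, the distribution $\varphi(u(t))$ is a constant, which we denote by $\varphi(u)$.

\begin{theorem}\label{thm:stationary}
There is $a_0>0$, depending only on $q,\alpha,\sigma$, such that the following holds for all $1\le L\le\infty$.
\begin{enumerate}
\item If $a\le-a_0$, there is exactly one entire solution $u^0$. It is stationary, and there are $c,C>0$ such that, for all self-adjoint $w\in\mathcal C_s$ and $t\ge s+1$,
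\[
 \|U(t,s)w-u^0(t)\|_{-\alpha}\le Ce^{-c(t-s)} .
\]
\item If $a\ge a_0$, there are stationary solutions $u^+$ and $u^-$ with $\pm\varphi(u^\pm)\ge\frac12\sqrt a$. The solution $u^\pm$ attracts, exponentially fast in $\|\cdot\|_{-\alpha}$, all solutions started in a neighbourhood of $u^\pm(s)$. This neighbourhood contains the constant $\pm\sqrt a$.
\end{enumerate}
\end{theorem}

\begin{remark}
The classical equation on the torus has a unique invariant measure for every $a$ \cite{HS22}. The coexistence of phases in finite volume is therefore a non-commutative effect. For free diffusions without a space variable, the failure of ergodicity in a double well was observed in \cite{BiS01}. We make no claim about stationary solutions for $|a|<a_0$. We also note that the noise is smoothed here in space only, while \cite{CHP25} smooths it in space and time. We do not compare the two regularisations.
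\end{remark}

\section{Feynman diagrams}
\label{sect:diagrams}

Fix $\kappa>0$ with
\begin{equation}\label{eq:kappa}
 \kappa\le\min\Big\{\alpha-\frac12,\ \frac{2-3\alpha}8,\ \frac1{42}\Big\}.
\end{equation}

\begin{definition}\label{def:diagram}
A \emph{diagram} is a finite rooted tree, whose edges are called \emph{tree lines}, together with \emph{noise lines} and \emph{marks}. A noise line joins two distinct non-root vertices, and a mark is attached to a non-root vertex. We require that:
\begin{enumerate}
\item at each non-root vertex, the numbers of children, of ends of noise lines and of marks add up to at most three;
\item no vertex is joined to one of its children by more than one noise line.
\end{enumerate}
Lines and marks are called \emph{edges}. The \emph{order} $d_e$ of an edge is $3+4\kappa$ for a tree line, $1+2\kappa$ for a noise line and $\alpha$ for a mark.
\end{definition}

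A function $k$ on $\R\times\X$ has \emph{order $d$ with constant $C_*$} if $|k|\le\int_0^2k_\nu\,\frac{d\nu}\nu$, where the functions $k_\nu\ge0$ vanish for $|t|>\nu^2$ and satisfy
\begin{equation}\label{eq:order}
 k_\nu\le C_*\nu^{-d},\qquad\sup_t\int_\X k_\nu(t,x)\,dx\le C_*\nu^{3-d}.
\end{equation}

\begin{proposition}\label{prp:diagram}
Consider a diagram with $V$ non-root vertices. To each line $e$ attach a function of order $d_e$ with constant $C_*$, evaluated at the difference of the positions of its ends. To each mark attach $t^{-\alpha/2}$, where $t$ is the time of its vertex. Fix the root anywhere, and integrate the absolute value of the product over the positions of the other vertices in $(0,1]\times\X$. The result is at most $K^V$, where $K$ depends only on $C_*$ and $\alpha$.
\end{proposition}

The proof rests on power counting. A \emph{cluster} $G$ is a non-empty set of vertices together with a set $E(G)$ of edges on these vertices, whose lines connect them. It is of \emph{root type} if it contains the root. Otherwise it is of \emph{boundary type} if $E(G)$ contains a mark, and of \emph{bulk type} if it does not. Put $\ell_G\coloneqq0,3,5$ in these three cases. If $G$ has $V$ non-root vertices, its degree is
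\[
 \omega(G)\coloneqq5V-\ell_G-\sum_{e\in E(G)}d_e .
\]
A cluster without edges has degree zero.

\begin{lemma}\label{lem:power}
There is $c>0$, depending only on $\alpha$, such that $\omega(G)\ge c|E(G)|$ for all clusters.
\end{lemma}

\begin{proof}
Assume $E(G)\ne\emptyset$. Since $|E(G)|\le4V$, it suffices to bound $\omega(G)$ below by a multiple of $V$. Let $n$ be the number of tree lines and $m$ the number of noise lines in $G$. As $\frac12+\kappa\le\alpha$, the orders of the noise lines and marks add up to at most $3\alpha V$. We have $n\le V$ for the root type and $n\le V-1$ otherwise. For the root and boundary types this gives
\[
 \omega(G)\ge(2-4\kappa-3\alpha)V\ge\tfrac12(2-3\alpha)V .
\]

For the bulk type we have $V\ge2$. Write $n=V-1-j$ with $j\ge0$. From $n+2m\le3V$ we get $m\le V+j$, and so
\[
 \omega_0\coloneqq5(V-1)-3n-m\ge V-2+2j .
\]
If $V=2$ and $j=0$, then $m\le1$ by condition (2) of \Cref{def:diagram}, so that $\omega_0\ge1$. Thus $\omega_0\ge V/3$ in all cases. Finally, $\omega(G)=\omega_0-4\kappa n-2\kappa m\ge V/3-7\kappa V\ge V/6$.
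\end{proof}

\begin{proof}[Proof of \Cref{prp:diagram}]
For a line $e$, let $k_{e,\nu}$ be as in \eqref{eq:order}. For a mark, put $k_{e,\nu}\coloneqq C\nu^{-\alpha}\mathbf 1_{0\le t\le\nu^2}$, with $C$ so large that $t^{-\alpha/2}\le\int_0^2k_{e,\nu}\frac{d\nu}\nu$ on $(0,1]$. Write $k_e^{\le\nu}\coloneqq\int_0^\nu k_{e,\nu'}\frac{d\nu'}{\nu'}$.

For a cluster $G$, let $I_G(\nu)$ be the integral of $\prod_{e\in E(G)}k_e^{\le\nu}$ over the positions of its vertices in $\R\times\X$, with the following variables held fixed:
\begin{itemize}
\item for the root type, the position of the root, over which we then take the supremum;
\item for the boundary type, the space coordinate of one vertex;
\item for the bulk type, the position of one vertex.
\end{itemize}
In the last two cases, translation invariance shows that the choice of the vertex and of the fixed value is irrelevant. We prove by induction on the number of edges that
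\begin{equation}\label{eq:cluster}
 I_G(\nu)\le K^{|E(G)|}\nu^{\omega(G)},\qquad0<\nu\le2 .
\end{equation}
This is an equality when there are no edges. Otherwise we single out the edge of largest scale:
\begin{equation}\label{eq:flow}
 \prod_ek_e^{\le\nu}=\sum_e\int_0^\nu\Big(k_{e,\nu'}\prod_{e'\ne e}k_{e'}^{\le\nu'}\Big)\frac{d\nu'}{\nu'} .
\end{equation}
Let $J$ be the integral of the bracket over positions, taken as in the definition of $I_G$. There are three cases.

(a) Removing $e$ leaves a cluster $G'$ of the same type. Then $J\le C\nu'^{-d_e}I_{G'}(\nu')$ and $\omega(G)=\omega(G')-d_e$.

(b) The edge $e$ is the only mark of a cluster of boundary type, and removing it leaves a bulk cluster $G'$. Integrate first over the other vertices and then over the time of the marked vertex. This gives $J\le C\nu'^{2-\alpha}I_{G'}(\nu')$, and $\omega(G)=\omega(G')+2-\alpha$.

(c) Removing the line $e$ leaves two clusters. Label them so that $G_1$ has the same type as $G$, and choose the fixed variables in $G_1$. Integrate over all vertices of $G_2$ except the end of $e$. If $G_2$ is of bulk type, the result is the constant $I_{G_2}(\nu')$. If it is of boundary type, the result is a function of the time of that end alone, with integral $I_{G_2}(\nu')$. In both cases, integrating the end against $k_{e,\nu'}$ and using \eqref{eq:order} gives
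\[
 J\le C\nu'^{\ell_{G_2}-d_e}I_{G_1}(\nu')I_{G_2}(\nu'),\qquad\omega(G)=\omega(G_1)+\omega(G_2)+\ell_{G_2}-d_e .
\]

In each case the induction hypothesis yields $J\le CK^{|E(G)|-1}\nu'^{\omega(G)}$, with $C$ depending only on $C_*$ and $\alpha$. By \eqref{eq:flow} and \Cref{lem:power},
\[
 I_G(\nu)\le\frac{C|E(G)|}{\omega(G)}K^{|E(G)|-1}\nu^{\omega(G)}\le\frac CcK^{|E(G)|-1}\nu^{\omega(G)} .
\]
This proves \eqref{eq:cluster} with $K=\max\{1,C/c\}$. The whole diagram is a cluster of root type with $|E|\le4V$ and $\omega\le5V$. Taking $\nu=2$ completes the proof.
\end{proof}

\section{The tree expansion}
\label{sect:trees}

We now solve \eqref{eq:reg} on $(0,1]$ for small complex data. We write $z=(t,x)$ and $Z_\rho=Z^0_\rho$. Smoothing kernels are measured in the norm
\[
 \|\rho\|_*\coloneqq\sup_{0<s\le2}s^{\kappa/2}\|\rho*P_s\|_{L^1}.
\]
Put $S_t\coloneqq P_t\,Q_{\rho,\rho}(t,\cdot)^2$ and define the renormalised kernel
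\begin{equation}\label{eq:Ptilde}
 \widetilde P_t\coloneqq\int_0^tP_{t-s}*S_s\,ds-c_2(\rho)P_t .
\end{equation}
The kernels $P$ and $\widetilde P$ are extended by zero outside $0<t\le1$, and $Q$ outside $|t|\le1$.

\begin{lemma}\label{lem:kernels}
Let $\|\rho\|_*,\|\rho'\|_*\le1$ and $z,z'\in(0,1]\times\X$. Then $\|Z_\rho(t)\|_{-\alpha}\le C$ and
\[
 \varphi\big(Z_\rho(z)Z_{\rho'}(z')\big)=Q_{\rho,\rho'}(z-z')-R(z,z'),\qquad|R(z,z')|\le C(tt')^{-\alpha/2}.
\]
Moreover, $Q_{\rho,\rho'}$ has order $1+2\kappa$, and $P,\widetilde P$ have order $3+4\kappa$, all with constant $C$.
\end{lemma}

\begin{proof}
Write $n_p(t)\coloneqq t^{-\frac32(1-\frac1p)}$. The semigroup property and \eqref{eq:heat} give, for $s\le2$,
\[
 \|\rho*P_s\|_{L^p}\le Cs^{-\kappa/2}n_p(s),\qquad\|\rho*\rho'*P_s\|_{L^p}\le Cs^{-\kappa}n_p(s).
\]
For $s\le1$ it follows that
\[
 \|P_sZ_\rho(t)\|_\infty^2\le C\int_s^{s+1}\|\rho*P_{s'}\|_{L^2}^2\,ds'\le Cs^{-1/2-\kappa}\le Cs^{-\alpha}.
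\]
The covariance equals $\int_{|t-t'|}^{t+t'}(\rho*\rho'*P_s)(x-x')\,ds$. Thus $R$ is the same integral over $(t+t',2)$, and $|R|\le C(t+t')^{-1/2-\kappa}\le C(tt')^{-\alpha/2}$. For the order of $Q$, take $k_\nu=2\nu^2|\rho*\rho'*P_{\nu^2}|\mathbf 1_{|t|\le\nu^2\le2}$.

We also have $|Q(s,x)|\le C|s|^{-1/2-\kappa}$, and hence $|S_s|\le Cs^{-1-2\kappa}P_s$. Rewrite \eqref{eq:Ptilde} as
\[
 \widetilde P_t=\int_0^t\!\!\int_\X S_s(y)\big(P_{t-s}(\cdot-y)-P_t\big)\,dy\,ds-P_t\int_t^1\!\!\int_\X S_s(y)\,dy\,ds .
\]
For $s\le t/2$, the $L^p$ norm of the bracket is at most $C(|y|+\sqrt s)\,t^{-1/2}n_p(t)$ by \eqref{eq:heat}. This range therefore contributes at most
\[
 Ct^{-1/2}n_p(t)\int_0^ts^{-1/2-2\kappa}\,ds\le Ct^{-2\kappa}n_p(t).
\]
The range $t/2<s<t$ and the last term are bounded pointwise by $Ct^{-2\kappa}P_t$. So $\|\widetilde P_t\|_{L^p}\le Ct^{-2\kappa}n_p(t)$, and the same is true of $P$. For either kernel $k$, take $k_\nu=(\log2)^{-1}|k|\,\mathbf 1_{\nu^2/4<t\le\nu^2}$.
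\end{proof}

Let $w\in\mathcal C_0$, $h(t)\coloneqq P_tw$ and $\mathcal IF(t)\coloneqq\int_0^tP_{t-s}F(s)\,ds$. Define $u^{(-1)}\coloneqq0$, $u^{(0)}\coloneqq h+Z_\rho$ and, for $n\ge1$,
\begin{equation}\label{eq:recursion}
 u^{(n)}\coloneqq\mathcal I\Big[-\!\!\sum_{i+j+k=n-1}\!\!u^{(i)}u^{(j)}u^{(k)}+(c_1D_1+M)u^{(n-1)}-c_2D_2u^{(n-2)}\Big],
\end{equation}
where $i,j,k\ge0$. Each $u^{(n)}$ is a polynomial in $(w,\rho,M)$ and takes values in $A_t$ at time $t$. Since $\rho$ is smooth and $3\alpha<2$, all the integrals below converge absolutely.

\begin{proposition}\label{prp:coefficients}
If $\|w\|_{-\alpha},\|\rho\|_*,|M|\le1$, then $\|u^{(n)}(z)\|\le K^n$ for all $n\ge1$ and $z\in(0,1]\times\X$.
\end{proposition}

\begin{proof}
\emph{Step 1: trees.} Consider planar rooted trees whose root has a single child. All other nodes are leaves, labelled $h$ or $Z$, or \emph{vertices}. A vertex is either ternary, or unary with a label $j\in\{0,1,2\}$. There are at most $K^n$ such trees with $n$ vertices.

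A tree $T$ encodes an iterated integral. The root is placed at $z$ and each vertex $i$ is integrated over $z_i\in(0,1]\times\X$, with the kernel $P$ joining it to its parent. A leaf attached to $i$ stands for $h(z_i)$ or $Z_\rho(z_i)$. A ternary vertex takes minus the ordered product of its three arguments, and a unary vertex applies $m_j\Gamma^j$. If the counterterms are omitted, $u^{(n)}$ is the sum of these integrals over all trees with $n$ vertices.

To include the counterterms, we distinguish two configurations of pairs of $Z$-leaves. A \emph{loop} is a pair of $Z$-leaves attached to the same vertex. A \emph{sunset} consists of two disjoint pairs, each joining a $Z$-leaf of a vertex $i$ to a $Z$-leaf of the same child $j$ of $i$. Each vertex in a loop or a sunset is ternary and contributes two of its leaves. So loops and sunsets with no leaf in common have no vertex in common.

The three terms of $D_1$ correspond to the three shapes of a loop, and the $18$ terms of $D_2$ to the shapes of a sunset. By \eqref{eq:recursion} and induction on $n$,
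\[
 u^{(n)}(z)=\sum_TX_T,\qquad X_T=\sum_{\mathcal S}X_{T,\mathcal S}.
\]
Here $\mathcal S$ runs over the sets of disjoint loops and sunsets of $T$. The term $X_{T,\mathcal S}$ is the integral of $T$, modified as follows. The two leaves of each pair in $\mathcal S$ are replaced by an auxiliary letter, which is then contracted. Each loop in $\mathcal S$ receives the factor $-c_1$. For each sunset in $\mathcal S$, the kernel $P(z_i-z_j)$ is replaced by $-c_2\,\delta(z_i-z_j)$.

It suffices to prove that $\|X_T\|\le K^n$. As $\varphi$ is faithful, this will follow from
\begin{equation}\label{eq:moment}
 \varphi\big((X_TX_T^*)^p\big)\le K^{2pn},\qquad p\ge1 .
\end{equation}

\emph{Step 2: the Wick rule.} The adjoint $X_T^*$ is the corresponding expression for the mirror image of $T$, with data $w^*,\bar\rho,\bar m_j$. So \eqref{eq:moment} involves a forest of $2p$ trees, and we now let $\mathcal S$ run over sets of disjoint loops and sunsets in this forest.

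Represent each $\Gamma^j$ at a unary vertex by $j$ nested pairs of auxiliary letters, and use a new letter for every auxiliary pair in the forest. Conditional expectations are bimodule maps. By \Cref{lem:contraction}, applied from the innermost contraction outwards, all contractions can therefore be performed by the final $\varphi$. The integrand is then a scalar multiple of $\varphi$ of a single word. Its letters are values of $h$ or $h^*$, which lie in $A_0$, and at most $10pn$ Gaussian letters, which are orthogonal to the past.

Apply \Cref{lem:coefficients} to this word. Write the covariance of each pair of $Z$-leaves as $Q-R$ and expand, colouring the pair $Q$ or $R$ accordingly. Give the pairs in $\mathcal S$ the colour $Q$. The terms are now indexed by
\begin{itemize}
\item a pairing $\pi$ of all $Z$-leaves of the forest;
\item a colouring of $\pi$;
\item a set $\mathcal S$ of loops and sunsets formed by $Q$-coloured pairs of $\pi$.
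\end{itemize}
Let $\hat\pi$ be $\pi$ together with the auxiliary pairs of the unary vertices. The factor $q^{\cro(\hat\pi)}\varphi_{\hat\pi}$ given by \Cref{lem:coefficients} \emph{does not depend on $\mathcal S$}, because the auxiliary letters of $\mathcal S$ occupy the places of the leaves that they replace. It depends only on the positions of the vertices that carry an $h$-leaf. Its modulus is at most $|q|^{\cro(\hat\pi)}$ times a factor $t_i^{-\alpha/2}$ for each $h$-leaf, where $i$ is the vertex of that leaf.

\emph{Step 3: cancellations.} Fix $\pi$ and its colouring. The $Q$-coloured loops and sunsets of $\pi$ are disjoint, and $\mathcal S$ is an arbitrary subset of them. Both ends of each of their pairs lie in the same tree and so carry the same smoothing kernel, $\rho$ or $\bar\rho$.

Summing over $\mathcal S$ replaces the factor $Q(0)$ of each loop by $Q(0)-c_1=0$. We may thus assume that there is no $Q$-coloured loop. The sum also replaces the factor $(PQ^2)(z_i-z_j)$ of each sunset by $(PQ^2-c_2\delta)(z_i-z_j)$. The upper vertex $i$ of a sunset has only the child $j$ and its two paired leaves. So $z_i$ occurs nowhere else, except in the kernel $P$ joining $i$ to its parent $i'$. By \eqref{eq:Ptilde}, integrating over $z_i$ produces $\widetilde P(z_{i'}-z_j)$. We delete $i$ and the two pairs, and attach $j$ to $i'$ with this kernel.

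\emph{Step 4: the bound.} Merge the $2p$ roots, which are all at $z$. Turn each remaining $Q$-coloured pair into a noise line. Turn each $h$-leaf, and each end of an $R$-coloured pair, into a mark. The result is a diagram in the sense of \Cref{def:diagram}, with at most $2pn$ non-root vertices. To check condition (2), note that the lower vertex of a deleted sunset has at most one leaf left. So a tree line accompanied by two noise lines would already have been a sunset, and all sunsets were removed.

By \Cref{lem:kernels} and \Cref{prp:diagram}, the term indexed by $\pi$ and its colouring has modulus at most $|q|^{\cro(\hat\pi)}K^{2pn}$. There are at most $2^{5pn}$ colourings, and the sum over $\pi$ is controlled by \eqref{eq:sumpairings}. This proves \eqref{eq:moment}.
\end{proof}

We give the complex vector space of data $\mathbf d=(w,\rho,M)$ the norm
\[
 \|\mathbf d\|\coloneqq\max\{\|w\|_{-\alpha},\|\rho\|_*,|M|\}.
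\]

\begin{proposition}\label{prp:local}
There are $\theta\in(0,1)$ and $C_0\ge1$, depending only on $q$ and $\alpha$, with the following property. If $\|\mathbf d\|\le\theta$, then \eqref{eq:reg} has a solution on $(0,1]$, of the form
\[
 u(t)=P_tw+Z_\rho(t)+v(\mathbf d)(t),\qquad\|v(\mathbf d)\|_\infty\le1 .
\]
It takes values in $A_t$ at time $t$. On this ball, the first two derivatives of $v$, as a map into the bounded continuous functions on $(0,1]\times\X$, have norm at most $C_0$.
\end{proposition}

\begin{proof}
Let $K\ge1$ be as in \Cref{prp:coefficients} and put $g\coloneqq1/(2K)$. The coefficient $u^{(n)}$ is homogeneous of degree $2n+1$, when $w$ and $\rho$ have weight one and $M$ has weight two. If $\|\mathbf d\|\le g$, we apply \Cref{prp:coefficients} to $(g^{-1/2}w,g^{-1/2}\rho,g^{-1}M)$ and obtain $\|u^{(n)}\|_\infty\le g^{1/2}2^{-n}$ for $n\ge1$.

So $v\coloneqq\sum_{n\ge1}u^{(n)}$ converges absolutely and is bounded by one. Summing \eqref{eq:recursion} over $n$ shows that $u^{(0)}+v$ is a solution. As a uniform limit of continuous polynomials, $v$ is holomorphic on the open ball of radius $g$. Cauchy's inequalities give the claim with $\theta=g/2$.
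\end{proof}

\section{Global solutions}
\label{sect:global}

Positivity enters only through the following maximum principle. Put
\[
 \psi(y)\coloneqq y\,(1+2y^2)^{-1/2},\qquad\mu_+\coloneqq\max\{\mu,0\}.
\]
Both $\psi(y)$ and $y-\psi(y)$ are increasing and positive for $y>0$.

\begin{lemma}\label{lem:max}
Let $\mu\in\R$ and let $b\colon\X\to A$ be bounded, continuous and self-adjoint. If $u$ is a bounded solution on $(0,1]$ of $(\partial_t-\Delta)u=\mu u-u^3$ with initial condition $b$, then $\|u(1)\|_\infty\le e^{\mu_+}\psi(\|b\|_\infty)$.
\end{lemma}

\begin{proof}
We may assume $b\ne0$. Let $Y$ solve $\dot Y=\mu Y-Y^3$ with $Y(0)=\|b\|_\infty$, and put $y(t)\coloneqq\|u(t)\|_\infty$. Choose $\Lambda$ so large that the odd function $F(x)\coloneqq(\Lambda+\mu)x-x^3$ is increasing on a symmetric interval containing all values of $y$ and $Y$ on $(0,1]$. Since $u$ is self-adjoint, functional calculus gives $\|F(u(t))\|_\infty\le F(y(t))$. Duhamel's formula for $\partial_t-\Delta+\Lambda$ then yields
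\[
 y(t)\le e^{-\Lambda t}\|b\|_\infty+\int_0^te^{-\Lambda(t-s)}F(y(s))\,ds .
\]
The function $Y$ satisfies the same relation with equality. Gronwall's lemma, applied to $(y-Y)_+$, gives $y\le Y$. Finally, $(Y^{-2})'=2-2\mu Y^{-2}$, so that $Y(1)^{-2}\ge e^{-2\mu_+}(Y(0)^{-2}+2)$.
\end{proof}

We next look at $u_\eps$ on a scale $r\in(0,1]$. Abbreviate $Z^s\coloneqq Z^s_{\sigma\varrho_\eps}$, and let
\[
 \|w\|_{(r)}\coloneqq r\sup_{0<t\le r^2}(t/r^2)^{\alpha/2}\|P_tw\|_\infty .
\]
This is the norm $\|\cdot\|_{-\alpha}$ of the rescaled field $r\,w(r\,\cdot)$ on $\X/r$. It satisfies
\begin{equation}\label{eq:norms}
 r\|w\|_{-\alpha}\le\|w\|_{(r)}\le r^{1-\alpha}\|w\|_{-\alpha},\qquad\|w\|_{(r)}\le r\|w\|_\infty .
\end{equation}
Since $\|\varrho_\eps*P_t\|_{L^2}^2\le Ct^{-3/2}$, we also have
\begin{equation}\label{eq:Zbound}
 \|P_{t'}Z^s(t)\|_\infty\le C\sigma\,t'^{-1/4}\qquad(0<t'\le1,\ 0\le t-s\le1).
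\end{equation}

\begin{lemma}\label{lem:scaling}
The field $r\,u_\eps(s+r^2t,rx)$ solves \eqref{eq:reg} on $\X/r$, for a rescaled white noise whose past at time $0$ is $A_s$, with
\[
 \rho=\rho_{r,\eps}\coloneqq\sigma r^{1/2}\varrho_{\eps/r},\qquad M=ar^2+M_{r,\eps}.
\]
There is $C_1$, depending only on $q,\alpha,\sigma$, such that for $0\le t-s\le1$
\[
 \|\rho_{r,\eps}\|_*,\quad|M_{r,\eps}|,\quad\|Z^s(t)\|_{(r)}\ \le\ \eta(r)\coloneqq C_1r^{1/2}.
\]
For fixed $r$, the pair $(\rho_{r,\eps},M_{r,\eps})$ is Cauchy as $\eps\to0$, and its limit in the completion does not depend on $\varrho$.
\end{lemma}

\begin{proof}
The field $r^{5/2}\xi(s+r^2t,rx)$ is a white noise that generates the same algebra, with the same operator $\Gamma$. This gives the form of $\rho_{r,\eps}$. For $|t|\le r^2$ put
\[
 Q^{(r)}(t,x)\coloneqq\sigma^2\int_{|t|}^{2r^2}(\varrho_\eps*\varrho_\eps*P_{t'})(x)\,dt' .
\]
A change of variables shows that $M_{r,\eps}=r^2(\delta_1D_1-\delta_2D_2)$, where
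\begin{align*}
 \delta_1&=\big(Q^{(1)}-Q^{(r)}\big)(0,0),\\
 \delta_2&=\int_{r^2}^1\!\int_\X P_t\,(Q^{(1)})^2\,dx\,dt+\int_0^{r^2}\!\!\int_\X P_t\,\big((Q^{(1)})^2-(Q^{(r)})^2\big)\,dx\,dt .
\end{align*}
We have $0\le Q^{(1)}\le C\sigma^2|t|^{-1/2}$ for $|t|\le1$. For $|t|\le r^2$ we have $0\le Q^{(r)}\le Q^{(1)}$ and $Q^{(1)}-Q^{(r)}\le C\sigma^2/r$. Hence $\delta_1\le C\sigma^2/r$ and $\delta_2\le C\sigma^4(1+|\log r|)$. By dominated convergence, both have limits as $\eps\to0$ that do not depend on $\varrho$.

Clearly $\|\varrho_{\eps/r}\|_*\le2$. The bound on $Z^s(t)$ follows from \eqref{eq:Zbound} and $\alpha>\frac12$. The Cauchy property of the kernels, also between different choices of $\varrho$, follows from
\[
 \|\varrho_{\eps'}*P_t-P_t\|_{L^1}\le C\min\{1,\eps'/\sqrt t\}\le C(\eps'/\sqrt t)^\kappa .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:step}
Suppose that $|a|r^2\le\theta/2$ and $\eta(r)\le\eta\le\theta/2$. Let $w=b+e$, where $b,e\in\mathcal C_s$ are self-adjoint, $b$ is continuous, and
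\[
 r\|b\|_\infty\le\theta/2,\qquad\|e\|_{(r)}\le\eta .
\]
Then the solution $u_\eps$ with initial condition $w$ exists on $(s,s+r^2]$, and on this interval
\begin{equation}\label{eq:step1}
 \|u_\eps(t)-P_{t-s}w-Z^s(t)\|_\infty\le1/r .
\end{equation}
Moreover, $b'\coloneqq u_\eps(s+r^2)-Z^s(s+r^2)$ satisfies
\begin{equation}\label{eq:step2}
 r\|b'\|_\infty\le e^{a_+r^2}\psi\big(r\|b\|_\infty\big)+(C_0+1)\eta .
\end{equation}
\end{lemma}

\begin{proof}
Let a tilde denote the rescaled fields. The data
\[
 \mathbf d=(\tilde b+\tilde e,\ \rho_{r,\eps},\ ar^2+M_{r,\eps}),\qquad\mathbf d_0=(\tilde b,\ 0,\ ar^2)
\]
have norm at most $\theta$, and $\|\mathbf d-\mathbf d_0\|\le\eta$. \Cref{prp:local} gives existence and \eqref{eq:step1}. It also gives
\[
 \tilde b'=\big[P_1\tilde b+v(\mathbf d_0)(1)\big]+P_1\tilde e+\big[v(\mathbf d)-v(\mathbf d_0)\big](1).
\]
The first bracket is the solution at time one of the deterministic equation, and is bounded by \Cref{lem:max}. The other two terms are bounded by $\eta$ and $C_0\eta$.
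\end{proof}

\begin{proof}[Proof of \Cref{thm:global}]
Since $\psi(\theta/2)<\theta/2$, we can choose $\eta_*\in(0,\theta/2]$ and $\gamma>0$, depending only on $q$ and $\alpha$, such that
\begin{equation}\label{eq:gamma}
 (1+\gamma)\big(e^{\eta_*}\psi(\theta/2)+(C_0+1)\eta_*\big)\le\theta/2 .
\end{equation}
Then choose $r_*\in(0,\frac12]$, depending only on $q,\alpha,\sigma,a$, with
\begin{equation}\label{eq:rstar}
 \eta(r_*)\le\eta_*,\qquad a_+r_*^2\le\eta_*,\qquad|a|r_*^2\le\theta/2 .
\end{equation}
Given $w$, take $r_0\in(0,r_*]$ with $r_0^{1-\alpha}\|w\|_{-\alpha}\le\eta_*$, and set
\[
 r_n\coloneqq\min\{(1+\gamma)^nr_0,\,r_*\},\qquad t_0\coloneqq s,\qquad t_{n+1}\coloneqq t_n+r_n^2 .
\]

(1) Put $b_0\coloneqq0$, $e_0\coloneqq w$ and $e_n\coloneqq Z^{t_{n-1}}(t_n)$ for $n\ge1$. By \eqref{eq:norms} and \Cref{lem:scaling}, $\|e_n\|_{(r_n)}\le\eta_*$ for all $n$. By induction, \Cref{lem:step} and \eqref{eq:gamma} show that $u_\eps$ exists up to time $t_n$ and that
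\[
 u_\eps(t_n)=b_n+e_n,\qquad r_n\|b_n\|_\infty\le\theta/2 .
\]
As $t_n\to\infty$, the solution is global.

Let $t\in(t_n,t_{n+1}]$ with $n\ge1$. Since $P_{t-t_n}e_n+Z^{t_n}(t)=Z^{t_{n-1}}(t)$, the estimate \eqref{eq:step1} gives $\|u_\eps(t)-Z^{t_{n-1}}(t)\|_\infty\le2/r_n$. Furthermore,
\[
 Z_\eps(t)-Z^{t_{n-1}}(t)=P_{t-t_{n-1}}Z^{t-1}(t_{n-1}),
\]
and this has norm at most $C/r_n$ by \eqref{eq:Zbound}, because $r_{n-1}^2\le t-t_{n-1}\le1$. Now either $r_n=r_*$, or $t-s\le\sum_{k\le n}r_k^2\le Cr_n^2$. This proves \eqref{eq:comingdown} for $t>t_1$.

For $t\in(s,t_1]$, each of $1/r_0$, $\|P_{t-s}w\|_\infty$ and $\|Z_\eps(t)-Z^s(t)\|_\infty$ is at most $C(t-s)^{-1/2}$. So \eqref{eq:comingdown} again follows from \eqref{eq:step1}.

(2) The times $t_n$ do not depend on $\eps$ or $\varrho$. On each interval $(t_n,t_{n+1}]$, the rescaled solution is $P_tw+Z_\rho+v(\mathbf d)$ for rescaled data $\mathbf d=(w,\rho,M)$ with $\|\mathbf d\|\le\theta$. By \Cref{lem:kernels} and \Cref{prp:local}, this is a Lipschitz function of $\mathbf d$ in the norm $\sup_t\|\cdot\|_{-\alpha}$. The components $\rho$ and $M$ are Cauchy by \Cref{lem:scaling}. Induction on $n$ and \eqref{eq:norms} show that $u_\eps$ is Cauchy, uniformly on $(s,t_n]$, with a limit independent of $\varrho$. For fixed $t>s$, the bounded terms in the decomposition of $u_\eps(t)-Z_\eps(t)$ used above converge in $\|\cdot\|_\infty$. Thus \eqref{eq:comingdown} passes to the limit.

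(3) One value of $r_0$ serves for all $w$ in a bounded set. The same induction then shows that $w\mapsto u_\eps(t)$ is Lipschitz on that set, uniformly in $\eps$. The flow property holds for each $\eps$, and this uniformity allows us to pass to the limit.
\end{proof}

\section{Stationary solutions}
\label{sect:stationary}

When $|a|$ is large, the noise is weak on the scale $|a|^{-1/2}$. Since it is also bounded in operator norm, it cannot move the solution out of a well.

\begin{proof}[Proof of \Cref{thm:stationary}]
Put $\mu_0\coloneqq\theta^2/4$ and $r\coloneqq(\mu_0/|a|)^{1/2}$, so that $\mu\coloneqq ar^2=\pm\mu_0$. Then $r$ and $\eta\coloneqq\eta(r)$ tend to zero as $|a|\to\infty$. Let $\bar y\coloneqq0$ if $a<0$, and let $\bar y$ be one of $\pm\sqrt{\mu_0}$ if $a>0$. The constant $\bar y$ is an equilibrium of the rescaled deterministic equation. So $v(\mathbf d_0)=0$ for $\mathbf d_0\coloneqq(\bar y,0,\mu)$.

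\emph{Step 1: a contraction.} In rescaled variables, the evolution over a time $r^2$ is the map
\[
 \mathcal T(w)=P_1w+v(w,\rho_{r,\eps},\mu+M_{r,\eps})(1)+Z_{\rho_{r,\eps}}(1).
\]
At the data $\mathbf d_0$, the derivative in $w$ of the first two terms is obtained by linearising the deterministic equation at the scalar $\bar y$. It equals $e^{\mu-3\bar y^2}P_1$, and its norm with respect to $\|\cdot\|_{-\alpha}$ is at most $e^{-\mu_0}$.

Choose $\delta\in(0,\theta/4]$ such that $k\coloneqq e^{-\mu_0}+C_0\delta<1$, and put $\delta'\coloneqq(C_0+1)\eta/(1-k)$. Take $|a|$ so large that $r\le\frac12$ and $(C_0+2)\delta'\le\delta/2$. The bound on the second derivative in \Cref{prp:local} shows that $\mathcal T$ is $k$-Lipschitz on the ball $\|w-\bar y\|_{-\alpha}\le\delta$. Moreover, $\|\mathcal T(\bar y)-\bar y\|_{-\alpha}\le(C_0+1)\eta$. Hence $\mathcal T$ maps the balls of radius $\delta'$ and $\delta$ into the corresponding balls at the next time. These bounds hold for every starting time and are uniform in $\eps$, so they also hold for the flow $U$. In the original variables the larger ball is
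\[
 B\coloneqq\{w=w^*:\ \|w-\bar y/r\|_{(r)}\le\delta\}.
\]

\emph{Step 2: the stationary solution.} By Step 1 and \Cref{thm:global}, the limit
\[
 \bar u(t)\coloneqq\lim_{n\to\infty}U(t,-nr^2)(\bar y/r)
\]
exists and is an entire solution. At times in $r^2\mathbb Z$ it lies within $\delta'$ of $\bar y/r$ in the norm $\|\cdot\|_{(r)}$. By \Cref{prp:local}, at all other times it lies within
\[
 \delta'+C_0\delta'+\eta\le\delta/2 .
\]
The contraction shows that only one entire solution stays in $B$ for all times. Every translate of $\bar u$ is such a solution, so $\bar u$ is stationary. The contraction, with the Lipschitz bound at intermediate times, also shows that every solution that is in $B$ at some time converges to $\bar u$ exponentially fast.

If $a>0$, then $\bar y/r=\pm\sqrt a$ and $\delta/r\le\frac12\sqrt a$. Thus $\|P_{r^2}\bar u(t)\mp\sqrt a\|_\infty\le\frac12\sqrt a$, and applying $\varphi$ proves (2).

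\emph{Step 3: global attraction for $a<0$.} Take $|a|$ so large that, in addition,
\[
 \eta\le\eta_*,\qquad(C_0+1)\eta\le\tfrac12\big(\delta/2-\psi(\delta/2)\big).
\]
Then $r_*=r$ satisfies \eqref{eq:rstar}, and we can use the construction in the proof of \Cref{thm:global}. After a time bounded independently of $w$, we have $n\ge1$ and $r_n=r$. From then on $\|e_n\|_{(r)}\le\eta$, and by \eqref{eq:step2} the numbers $y_n\coloneqq r\|b_n\|_\infty\le\theta/2$ satisfy
\[
 y_{n+1}\le\psi(y_n)+(C_0+1)\eta .
\]
As long as $y_n\ge\delta/2$, they decrease by a fixed positive amount at each step. Since $\eta\le\delta/2$, the solution $u_\eps$ enters $B$ after a time bounded independently of $w$ and $\eps$. It then lies in $B$ at all later times $t_n$, and so does its limit.

Together with Step 2 and \eqref{eq:comingdown}, this gives the estimate in (1), with $u^0=\bar u$. Applying it to an arbitrary entire solution and letting $s\to-\infty$ gives uniqueness. All the conditions imposed on $|a|$ depend only on $q$, $\alpha$ and $\sigma$.
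\end{proof}

\end{document}
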